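# Non-self-averaging in spread-out Ising spin glasses: a proof of hyperuniversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lundow and Campbell found numerically that the peak heights of the non-self-averaging parameters $U_{nn}$ of Ising spin glasses do not depend on the dimension $d$. We prove this hyperuniversality for Gaussian interactions of range $W$ on a periodic lattice of side $L$, whenever $W\ge L^\alpha$ with $\alpha>\max(1-d/6,1/3)$. Throughout the critical window, the whole sample-to-sample law of the overlap distribution converges to one limit, the same in every dimension. In the paramagnetic regime we obtain the exact Aharony–Harris amplitude of these models for $d\le7$. It is not hyperuniversal.

## I. Introduction

The variation of the overlap $q$ from one spin glass sample to another is measured by

$$U_{nn}=\frac{\operatorname{var}\langle|q|^n\rangle}{[\langle|q|^n\rangle]^2},\tag{1}$$

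where $\langle\cdot\rangle$ is the Gibbs average and $[\cdot]$ the disorder average.

Aharony and Harris [1] argued that such ratios are of order $(\xi/L)^d$ when the correlation length $\xi$ is much smaller than $L$, and of order one at criticality. Lundow and Campbell [2] simulated near-neighbor models in dimensions 2, 3, 4, 5 and 7. In each they found peaks of $U_{22},U_{33},U_{44}$ close to $0.21,0.40,0.62$, and they inferred that the critical overlap distribution is independent of $d$. They also fitted $U_{22}=(K_d\xi/L)^d$ with $K_d\approx2.6$.

The cubic replica field theory [3] predicts mean-field finite-size scaling when only its zero mode matters [4]. Rigorous results on the critical scale concern the Sherrington–Kirkpatrick (SK) model. At $\beta=1$, Du and Huang [5] proved that the quenched law of $N^{1/3}q$ converges to a random measure built from the Airy$_1$ process. Pei [6] treated other coupling distributions, and Cheng et al. [7] the near-critical free energy. For lattice models, convergence to mean-field theory is known for free energies and unscaled local overlaps, at large range [8] or large dimension [9]. Those results do not resolve the critical window.

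Here we prove that the critical scaling functions of spread-out lattice models exist and are independent of dimension. In three dimensions any range $W\ge L^{1/2+\epsilon}$ is allowed. We then compute the paramagnetic amplitude. The range must grow with $L$, so the near-neighbor case remains open.

## II. Models

The $N=L^d$ spins $\sigma_i=\pm1$ lie on $(\mathbb Z/L\mathbb Z)^d$, with

$$\mathcal H=-\sum_{i<j}J_{ij}\sigma_i\sigma_j .$$

The $J_{ij}$ are independent centered Gaussians of variance $S_{ij}$. The matrix $S$ is symmetric and translation invariant, with zero diagonal and row sums 1. Its eigenvalues are $\hat S(p)$. We assume, for some $0<\delta\le1/3$, that

$$\max_{ij}S_{ij}\le N^{-1/3-\delta},\qquad\sum_{p\ne0}\Big(\frac{|\hat S(p)|}{1-|\hat S(p)|}\Big)^2\le N^{2/3-\delta}.\tag{H}$$

In the *range-$W$ model*, $S_{ij}$ is constant on $0<|i-j|_\infty\le W$ and zero elsewhere. Sections IX and X show that it satisfies (H) for large $L$ if, for a fixed $\epsilon>0$,

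$$L^{\max(1-d/6,\,1/3)+\epsilon}\le W<L/2.\tag{2}$$

For replicas $a\ne b$ put $q_i^{ab}=\sigma_i^a\sigma_i^b$, $q^{ab}=N^{-1}\sum_iq_i^{ab}$ and $Q^{ab}=N^{1/3}q^{ab}$. Write $\nu=[\langle\cdot\rangle]$.

**Theorem 1.** There is a family of laws $\mathbb E_x$, $x\in\mathbb R$, with the following property. Let $\beta^2=1+xN^{-1/3}$ with $|x|\le B$, and let $f$ be a polynomial in the $Q^{ab}$. Under (H), for large $N$,

$$|\nu(f)-\mathbb E_xf|\le C(\delta,B,f)\,N^{-\delta}\log N.$$

For every $n\ge1$, $U_{nn}$ converges uniformly on $|x|\le B$ to a continuous function $\mathcal U_n(x)$ that depends on neither $d$ nor $S$. In particular the peak heights $\max_{|x|\le B}U_{nn}$ have the same limits in all dimensions. The limit is nontrivial: $\mathcal U_2(x)\sim12x^{-6}$ as $x\to-\infty$.

**Theorem 2.** Consider the range-$W$ model under (2), with $d\le7$. Put $\tau=1-\beta^2>0$ and let $\xi=W/\sqrt{6\tau}$ be the mean-field correlation length. Suppose that $\xi/W\to\infty$ and $\xi/L\to0$. If $d\ge5$, suppose also that $\xi\le W^2$. Then for even $n$,

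$$U_{nn}\sim\frac{n^2\,\Gamma(4-d/2)}{2(4\pi)^{d/2}}\Big(\frac{216\,\xi^{6-d}}{W^6}\Big)^2\Big(\frac\xi L\Big)^d.\tag{3}$$

From now on we assume (H), $1/2\le\beta^2\le1+BN^{-1/3}$, and $N$ large. We put $v=\beta^2S$, and $\Pi$ is the matrix with all entries $1/N$. For a translation-invariant kernel, $\|A\|_r$ is the $\ell^r$ norm of a row. Implicit constants may depend on $\delta$, $B$, polynomial degrees and expansion orders, but not on $N$ or on sites.

Condition (H) gives $1-|\hat S(p)|\ge\frac12N^{-1/3+\delta/2}$ for $p\ne0$. Since $s^{k-2}(1-s)\lesssim1/k$ on $[0,1]$, it also gives

$$\frac1N\sum_{p\ne0}\frac{|\hat S(p)|^k}{1-|\hat S(p)|}\lesssim\frac{N^{-1/3-\delta}}k\qquad(k\ge2).\tag{4}$$

## III. Overlap tails

We use two classical inequalities.

- Brascamp–Lieb [10]: under a density proportional to $e^{-V}$ with $V''>0$, one has $\operatorname{var}\psi\le E\,\nabla\psi\cdot(V'')^{-1}\nabla\psi$.
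- Nelson [11]: the Ornstein–Uhlenbeck operator with correlation $2^{-1/2}$ is a contraction from Gaussian $L^{3/2}$ to $L^2$.

The first has been combined with spin flips before [9,12]. We apply it to a fractional moment, which gives the critical scale on both sides of $\beta=1$.

**Lemma 1.** Let $0\le\theta\le1/8$ and $(1-\theta)^2\beta^2<1$, and put $\mathcal G=(1-(1-\theta)^2v)^{-1}$. For a nonzero vector $k\ge0$ and $s>0$,

$$\nu\Big(\Big|\sum_ik_iq_i^{12}\Big|>4\theta^2k\cdot\mathcal G\mathbf 1+s\Big)\le2\exp\Big(-\frac{3s^2}{16\,k\cdot\mathcal Gk}\Big).$$

The same bound holds if some bond variances are lowered.

*Proof.* Add $\sum_iy_i\sigma_i$ to $-\beta\mathcal H$, with independent $y_i\sim\mathcal N(0,h_i)$, and call the partition function $Z_y$. Put

$$\Lambda=e^{-\sum h_i/2}\frac{Z_y}{Z_0},\qquad F_i=\langle\sigma_i\rangle_y,\qquad\mu_i=\frac{E\,\Lambda^{3/2}F_i^2}{E\,\Lambda^{3/2}}.$$

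Gaussian integration by parts gives $\partial_{h_i}\log E\Lambda^{3/2}=\frac38\mu_i$.

Fix $i$. Write $\beta J_{ij}=\sqrt{v_{ij}}z_j$ and $y_i=\sqrt{h_i}z_i$, and condition on all other disorder. Flipping $\sigma_i$ shows that $Z_y$ and $Z_0$ are even in $z$ and that $F_i$ is odd.

The Hessians of $\log Z_y$ and $\log Z_0$ are covariance matrices. By Cauchy–Schwarz the first dominates $gg^T$, where $g=\nabla F_i$. Also $\nabla(F_iZ_y)=Z_yr$, with $|r|^2=h_i+\sum_jv_{ij}F_j^2$.

Apply Brascamp–Lieb to

$$\psi=F_iZ_y^{1-\theta},\qquad e^{-V}=e^{-|z|^2/2}Z_y^{2\theta-1/2}Z_0^{-3/2}.$$

Here $\psi$ has mean zero and $V''\ge1+\frac14gg^T$. Moreover $\nabla\psi=Z_y^{1-\theta}r'$ with $r'=(1-\theta)r+\theta g$, and

$$r'\cdot(1+\tfrac14gg^T)^{-1}r'=\sup_w\{2w\cdot r'-|w|^2-\tfrac14(w\cdot g)^2\}\le(1-\theta)^2|r|^2+4\theta^2.$$

Integrating the unnormalized inequality over the remaining disorder gives

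$$\mu_i\le(1-\theta)^2\Big(h_i+\sum_jv_{ij}\mu_j\Big)+4\theta^2 .$$

This remains true if the actual variances are smaller than $v$. Since $\mathcal G$ has nonnegative entries, $\mu\le\mathcal G(h+4\theta^2\mathbf 1)$. Integrating from $0$ to $h$ yields

$$\log E\Lambda^{3/2}\le\tfrac3{16}h\cdot\mathcal Gh+\tfrac32\theta^2h\cdot\mathcal G\mathbf 1.$$

At fixed $J$, Nelson's inequality reads $\langle\exp\frac12\sum_ih_iq_i^{12}\rangle^{3/4}\le E_y\Lambda^{3/2}$. A Gibbs probability is at most its power $3/4$. Markov's inequality with $h=sk/(k\cdot\mathcal Gk)$ therefore bounds the upper tail. The lower tail follows by flipping one replica. ∎

Take $\theta=(B+1)N^{-1/3}$. The eigenvalues of $\mathcal G$ are then at most $1/\theta$ for $p=0$ and $1/(1-|\hat S(p)|)$ otherwise. Thus $Q^{ab}$ has uniformly sub-Gaussian tails. By (4), for $1\le M\le N^{1/3}$ and each fixed $k$,

$$\nu\Big(\Big|\sum_j(v^M)_{ij}q_j^{ab}\Big|^k\Big)\lesssim\rho_M^k,\qquad\rho_M=(N^{1/3}M)^{-1/2}.\tag{5}$$

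## IV. Cavity equations

Let summed replica indices run over $1,\dots,m$. By exchangeability, the $\nu$-average of such a sum is a polynomial in $m$ for large $m$. We always mean its value at $m=0$. This is shorthand for a finite linear combination of ordinary averages. Sums may be nested, because evaluation at zero respects products. Gaussian integration by parts [13] then reads

$$\frac{\partial\nu(F)}{\partial v_{ij}}=\sum_{a<b}\nu(Fq_i^{ab}q_j^{ab}).\tag{6}$$

We use an algebraic form of the Hubbard–Stratonovich transformation. Put $\phi_i^{ab}=\sum_jv_{ij}q_j^{ab}$. Introduce variables $u_i^{ab}$ with derivatives $\partial_i^{ab}$, and let $\Delta=\frac12\sum_{ij}\sum_{a<b}v_{ij}\partial_i^{ab}\partial_j^{ab}$. For a polynomial $P(u)$ and a function $F$ of the spins, define

$$\omega(PF)=\nu\big(F\,(e^\Delta P)(\phi)\big).$$

We omit replica indices when they are clear. Since $e^\Delta u_ie^{-\Delta}=u_i+(v\partial)_i$,

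$$\omega(u_iP)=\sum_jv_{ij}\,\omega(q_jP+\partial_jP).\tag{7}$$

Let $\zeta(y)$ be the average of $\exp\sum_{a<b}y^{ab}s^as^b$ over independent uniform signs $s^a$:

$$\zeta(y)=1+\tfrac12\sum_{a<b}(y^{ab})^2+\sum_{a<b<c}y^{ab}y^{bc}y^{ac}+\cdots.$$

Let $\Theta^{ab}(y)=y^{ab}+R^{ab}(y)$ be the Taylor polynomial of degree $K$ of $\partial\log\zeta/\partial y^{ab}$. The terms of $R$ have degree at least two. Each monomial of $y^{ab}R^{ab}$ is *neutral*, meaning that every replica occurs in it an even number of times.

**Lemma 2.** Let $P$ be a monomial. Let $|F|\le1$ depend on a fixed number of replicas and not on site $j$. Then

$$\omega(q_j^{ab}PF)=\omega(\Theta^{ab}(u_j)PF)+O(N^{-K/6}).$$

*Proof.* We use Talagrand's cavity interpolation [13]. Let $\nu_s$ have the variances at $j$ multiplied by $s$. By (6), $\frac d{ds}\nu_s(X)=\nu_s(X\,q_j\cdot\phi_j)$, where the dot sums over pairs. The bound (5) holds for $\nu_s$, so for bounded $X$,

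$$\nu(X)=\sum_{k\le K}\frac{\nu_0(X(q_j\cdot\phi_j)^k)}{k!}+O(N^{-K/6}).\tag{8}$$

Under $\nu_0$ the spins at $j$ are independent and uniform.

Let $\phi'$ be $\phi$ without the contribution of site $j$. Any polynomial $Y$ satisfies $Y(\phi)=(e^{q_j\cdot(v\partial)_j}Y)(\phi')$. As $v_{jj}=0$, the operators $\phi_j$ and $(v\partial)_j$ commute. Put $y=\phi_j+(v\partial)_j$.

By (8), up to terms of degree above $K$ in these operators, the difference of the two averages in the lemma is

$$\nu_0\Big(F\,\Big(\frac{\partial\zeta}{\partial y^{ab}}-\Theta^{ab}\zeta\Big)(y)\,(e^\Delta P)(\phi')\Big).$$

The bracket has no terms of degree at most $K$. Each factor $\phi_j$ costs $O(N^{-1/6})$ by (5), and each $(v\partial)_j$ costs $O(N^{-1/3})$ by (H). ∎

Insert Lemma 2 into (7) and solve for the linear part. This gives

$$\omega(u_iP)=\omega(w_iP)+\sum_jG_{ij}\,\omega\big(R(u_j)P+\partial_jP\big)+O(N^{1-K/6}).\tag{9}$$

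With $M_*=\lfloor N^{1/3-\delta/2}\rfloor$, we use three versions:

- **(a)** $w=v^Mu$ and $G=v+\dots+v^M$, for $1\le M\le M_*$.
- **(b)** $w_i=\bar u=N^{-1}\sum_ju_j$ and $G=\sum_{k\ge1}(1-\Pi)v^k$.
- **(c)** $w=0$ and $G=v(1-v)^{-1}$, for $1-\beta^2\ge1/M_*$.

Parseval's identity, (H) and (4) give, in all three,

$$\|G\|_2^2+\|G\|_\infty\lesssim N^{-1/3-\delta},\qquad\|G\|_1\le N^{1/2}\|G\|_2\lesssim M_*.\tag{10}$$

In version (a), (4) and (5) further give

$$\|G\|_1\lesssim M,\qquad\|Gv^M\|_\infty\lesssim\rho_M^2,\qquad|\omega(w_{i_1}\cdots w_{i_k})|\lesssim\rho_M^k.\tag{11}$$

## V. Graphs

A *graph* here is a finite multigraph with a root, a ghost vertex and $V$ internal vertices. Edges to the ghost are called *legs*. Every edge carries a pair of replicas. Every internal vertex is neutral, has degree at least three, and is joined to the root by a path avoiding the ghost.

Give each leg a weight $\rho\le1$, and each other edge the absolute value of a symmetric translation-invariant kernel $G_e$. The *value* of the graph is the product of the weights, summed over the positions of the internal vertices. Edge ends at the root sit at arbitrary fixed sites. Let $\ell$ be the number of independent cycles after the legs are removed.

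**Lemma 3.** Suppose that $\|G_e\|_1\le\eta_1/\rho$ and $\|G_e\|_2^2,\|G_e\|_\infty\le\eta_2\rho$, with $\eta_2\le\eta_1\le1$.

(i) The value is at most $\eta_1^V$.

(ii) If the root is also neutral, has degree at least three and carries a leg, the value is at most $\eta_2^\ell\rho^3$.

*Proof.* We use $st$-numberings [14]. Given an edge $st$ of a 2-connected graph, its vertices can be ordered from $s$ to $t$ so that every other vertex has both an earlier and a later neighbor.

Add an auxiliary edge from root to ghost, and decompose the graph into blocks, ignoring self-loops. Call the block of the auxiliary edge the main block. Every other block is attached at a base vertex, which is not the ghost. Such a block is not a single edge, because one edge cannot cut off a set of neutral vertices.

Order the main block from root to ghost, and every other block from its base to a neighbor of the base. Concatenate these orders outward from the main block, keeping the ghost last. Every internal vertex now has $k\ge1$ edges to earlier vertices.

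Sum over the positions in reverse order. By Hölder's inequality a vertex costs at most $\eta_1/\rho$ if $k=1$, and $(\eta_2\rho)^{k-1}$ if $k\ge2$. A self-loop costs $\eta_2\rho$. This gives the stated powers of $\eta_1$ and $\eta_2$. What remains is a factor $\rho$ for every edge, $\rho^{-2}$ for each vertex with $k=1$, and $\rho^{-1}$ for each vertex with $k\ge2$.

Assign the $\rho$ of each edge to its earlier end. The base of a block other than the main one receives at least two factors from that block. Let it pass one to the last vertex of the block, which has $k\ge2$. Every internal vertex then holds a factor from the block in which it is not the base.

A vertex with $k=1$ has a third edge end. This belongs to a forward edge, a self-loop or a further block, and supplies a second factor. All negative powers of $\rho$ are therefore cancelled, which proves (i).

In (ii), neutrality forces a second leg, so the leg at the root lies on a cycle. The root thus receives two factors from the main block. Its third edge end supplies another. ∎

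We now iterate (9). Call the factors $u$ *open* and the factors $w$ *closed*. Applied to an open factor, (9) closes it, pairs it with another factor, or joins it to a new vertex bearing at least two open factors.

Continue until no open factor is left (a *finished* term) or $V_0$ vertices have been created (an *unfinished* term). Apart from position sums, the number of terms is independent of $N$.

In finished terms, draw closed factors as legs. Pairing with a closed factor gives zero in version (b). In version (a) it gives an entry of $Gv^M$, which by (11) can be bounded by two legs.

Call an error *negligible* if it can be made smaller than any prescribed power of $1/N$ by choosing first $V_0$ and then $K$ large.

**Lemma 4.** In versions (b) and (c), the unfinished terms and the accumulated errors of (9) are negligible.

*Proof.* We prove the following statement along an increasing sequence of scales $M$.

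> $(\mathrm P_M)$ For every monomial $P$, up to an arbitrarily high power of $1/N$, $|\omega(P)|$ is bounded by a constant times a finite sum of graph values. These graphs have the kernel (a) at scale $M$ and leg weight $\rho_M$. Their root has one edge end for each factor of $P$, with the site and replica pair of that factor.

Statement $(\mathrm P_1)$ holds because $|\omega(P)|\lesssim\rho_1^{\deg P}$ by (5) and (H).

Assume $(\mathrm P_M)$. Expand with (a) at a scale $M'$ with $M\le M'\le\min(N^{\delta/8}M,M_*)$. If $M=M_*$, expand with (b) or (c) instead.

In an unfinished term, write the closed factors as linear combinations of the $u$, and apply $(\mathrm P_M)$ to all remaining factors. Gluing produces graphs with at least $V_0$ internal vertices, since it preserves degrees, neutrality and connection to the root. Their kernels are those above, possibly convolved with kernels of bounded $\ell^1$ norm.

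We have $M\rho_M\le N^{-\delta/4}$ and $\rho_M\ge N^{-1/3}$. By (10) and (11), Lemma 3(i) applies with $\rho=\rho_M$ and $\eta_1=O(N^{-\delta/8})$. These graphs contribute $O(N^{-V_0\delta/8})$.

Fix $V_0$ large. The errors of (9) and $(\mathrm P_M)$ are multiplied by at most $O(N^{V_0})$, so they can be made as small as required afterwards. In version (a), the finished terms and (11) give $(\mathrm P_{M'})$. A bounded number of steps reaches $M_*$, and one more step proves the lemma. ∎

## VI. The SK model

We construct $\mathbb E_x$ from the profile $S^{\rm SK}_{ij}=1/(N-1)$, $i\ne j$, which satisfies (H). Let $\nu_N$ be its average, with bond variance $s_N=(1+xN^{-1/3})/(N-1)$. Let $\nu'$ have $N$ spins and bond variance $s_{N+1}$. Put

$$\varepsilon=N^{-1/3},\qquad E_2=\tfrac12\sum_{a<b}(Q^{ab})^2,\qquad E_3=\sum_{a<b<c}Q^{ab}Q^{bc}Q^{ac}.$$

In this section $\partial$ denotes differentiation in $Q$. Lemma 1 bounds all Taylor remainders, uniformly for $|x|\le B$.

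With $N+1$ spins, the rescaled overlap is $(1+\varepsilon^3)^{-2/3}(Q+\varepsilon^2q_{N+1})$. The cavity field of the last spin is $(\varepsilon+x\varepsilon^2+O(\varepsilon^5))Q$. As in (8), averaging over this spin inserts $\zeta(y)$ with $y=\varepsilon Q+\varepsilon^2(xQ+\partial)$, where $\partial$ acts only on the observable. Hence

$$\nu_{N+1}(f)=\nu'\big(f+\varepsilon^2E_2f+\varepsilon^3(2xE_2+E_3+\tfrac13Q\cdot\partial)f\big)+O(\varepsilon^4).\tag{12}$$

By (6), differentiation in the bond variance inserts $\varepsilon^{-4}E_2$. Also $s_{N+1}-s_N=-\varepsilon^6-\frac43x\varepsilon^7+O(\varepsilon^9)$. Therefore

$$\nu'(f)=\nu_N\big(f-(\varepsilon^2+\tfrac43x\varepsilon^3)E_2f\big)+O(\varepsilon^4).\tag{13}$$

Site symmetry gives $\nu_{N+1}(Q^{ab}P)=(N+1)^{1/3}\nu_{N+1}(q_{N+1}^{ab}P)$. Expand the left side by (12), and the right side by inserting $\partial\zeta/\partial y^{ab}$. Comparing the terms of order $\varepsilon$ yields

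$$\nu_N\Big(\partial^{ab}P+xQ^{ab}P+\sum_{c\ne a,b}Q^{ac}Q^{cb}P\Big)=O(\varepsilon).\tag{14}$$

Take $P=Q^{ab}f$ and sum over $a<b$. Since $\sum_{a<b}1=0$ at $m=0$, we get $\nu_N((2xE_2+3E_3+Q\cdot\partial)f)=O(\varepsilon)$. Then (12) and (13) give

$$\nu_{N+1}(f)-\nu_N(f)=\tfrac13\varepsilon^3\nu_N\big((2xE_2+3E_3+Q\cdot\partial)f\big)+O(\varepsilon^4)=O(N^{-4/3}).$$

Thus all moments converge at rate $N^{-1/3}$, uniformly for $|x|\le B$, and their limits are continuous in $x$. By the sub-Gaussian tails they determine a law $\mathbb E_x$. Equation (14) with $P=Q^{ab}$ shows that $Q^{ab}$ is not identically zero under this law. At $x=0$ the quenched overlap law is the Airy$_1$ law of Ref. [5].

## VII. The critical window

We now prove the convergence in Theorem 1. Put $S_t=(1-t)S+tS^{\rm SK}$. Both conditions in (H) are convex, so all preceding estimates hold uniformly in $t$. The kernel $\dot v=\beta^2(S^{\rm SK}-S)$ has zero diagonal and zero row sums.

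Fix $t$, and subtract a constant from $f$ so that $\nu(f)=0$ at this $t$. Let $\tilde f=e^{-\Delta}f(N^{1/3}\bar u/\beta^2)$. It is a polynomial in $N^{1/3}\bar u$ with bounded coefficients, and $\omega(\tilde fF)=\nu(fF)$. By Lemma 1,

$$\omega(\tilde f)=0,\qquad|\omega(\tilde f\,\bar u^{a_1b_1}\cdots\bar u^{a_kb_k})|\lesssim N^{-k/3}.\tag{15}$$

Write $\simeq$ for equality up to negligible errors, and let dots now sum over sites. Equation (6) and two applications of Lemma 2 give

$$\frac d{dt}\nu(f)\simeq\frac12\sum_{a<b}\omega\big(\tilde f\;\Theta^{ab}\cdot\dot v\,\Theta^{ab}\big).$$

Use version (b) of (9). Its kernel has zero row sums, so $\tilde f$ is never differentiated. Let $A$ be a symmetric translation-invariant kernel with zero row sums, and let $R'=\partial R^{ab}/\partial u^{ab}$. Inside $\omega(\tilde f\,\cdot)$ we have

$$u\cdot Au\simeq u\cdot GAR+\operatorname{tr}GA,\qquad u\cdot AR\simeq R\cdot GAR+(GA)_{00}\sum_jR'(u_j).$$

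The trace drops out by (15). Substituting $\Theta=u+R$ and putting $D=(1+G)^2\dot v$, we obtain

$$\frac d{dt}\nu(f)\simeq\frac12\sum_{a<b}\omega\Big(\tilde f\Big\{R\cdot DR+D_{00}\sum_jR'(u_j)\Big\}\Big).\tag{16}$$

The kernel $\dot v$ satisfies (10), and $\|\dot v\|_1\le4$. By Young's inequality, $D/(1+\|G\|_1)$ also satisfies (10).

Expand (16). By Lemma 4 only finished terms matter. Each is a connected graph with one edge $D$, in which all vertices are neutral and have degree at least three. There are three cases.

1. A graph without legs contributes a multiple of $\omega(\tilde f)=0$.
2. A tree contributes zero, because summing over a leaf gives a row sum of $G$ or $D$.
3. Any other graph has $\ell\ge1$. Choose a vertex carrying a leg as its root. By (10) and (15), Lemma 3(ii) applies with $\rho=N^{-1/3}$ and $\eta_2=O(N^{-\delta})$. The sum over the $N$ positions of the root cancels the factor $\rho^3$.

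It follows that

$$\Big|\frac d{dt}\nu(f)\Big|\lesssim N^{-\delta}(1+\|G\|_1).$$

On the complement of the constants, $S_t=(1-t)S-t/(N-1)$. Hence $\|(1-\Pi)S_t^k\|_1\le2(1-t/2)^k$. Together with (10), this gives $\|G\|_1\lesssim\min(M_*,1/t)$.

Integration over $t$ now bounds the difference from the SK model by $O(N^{-\delta}\log N)$. With Section VI, this proves the moment estimate of Theorem 1.

Let $x_N\to x$. Convergence of moments and the sub-Gaussian tails imply convergence in law of the array, with uniform integrability of all powers. Therefore

$$U_{nn}\to\mathcal U_n(x)=\frac{\mathbb E_x|Q^{12}|^n|Q^{34}|^n}{(\mathbb E_x|Q^{12}|^n)^2}-1 .$$

As the sequence $x_N$ was arbitrary, the convergence is locally uniform. The joint laws of $Q^{12},Q^{34},\dots$ determine the law of the quenched overlap distribution, so that law converges too. The behavior as $x\to-\infty$ is derived in the next section.

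## VIII. The paramagnetic regime

Let $\tau=1-\beta^2\ge1/M_*$ and use version (c). Put

$$I_k=\frac1N\sum_p\hat G(p)^k,\qquad\mathcal I=\|G\|_2^2+\|G\|_\infty,\qquad\gamma=\mathcal I/\tau.$$

**Lemma 5.** If $\mathcal I=o(I_4)$ and $\mathcal I^2=o(\tau^3I_4)$, then $U_{nn}\sim3n^2I_4/(N\tau^2)$ for even $n$.

*Proof.* Since $I_4\le\mathcal I/\tau^2$, the second hypothesis gives $\gamma\to0$. The term $p=0$ of $I_2$ gives $1/(N\tau^3)\lesssim\gamma$.

Order by order in the number of vertices, (9) has a unique solution. By Wick's theorem this is the Feynman series with propagator $G$, whose vertices are the Taylor coefficients of $\log\zeta$ of degree at least three. Lemmas 3(i) and 4 justify its truncation. Cumulants are therefore sums over connected graphs, up to negligible errors.

The cumulants of $\bar u$ under $\omega$ are those of $\beta^2q$, except for an extra variance $\beta^2/N$. Put $X^{ab}=(N\tau)^{1/2}q^{ab}$. The graph without vertices gives $X^{ab}$ variance 1.

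In any other connected graph, each external line contributes $\beta^2/(N\tau)$. Treat these lines as legs, and use Lemma 3(ii) with $\rho=\tau$, $\eta_1=1$ and $\eta_2=\gamma$. The contribution to a cumulant of $k$ variables $X$ is

$$O\big((N\tau^3)^{1-k/2}\gamma^\ell\big).\tag{17}$$

In particular the variance of $X^{12}$ tends to 1 and its higher cumulants tend to 0.

Consider cumulants involving both $X^{12}$ and $X^{34}$. They vanish unless each variable occurs an even number of times. In a tree, neutrality forces every edge to carry 12 or 34, so some vertex carries both. Its coefficient is a joint cumulant of the independent signs $s^1s^2$ and $s^3s^4$, which is zero.

Mixed cumulants thus start at one loop. By (17), those of order $k\ge6$ are $O(\gamma^2/N\tau^3)$, and so are the terms with $k=4$ and $\ell\ge2$. By hypothesis this is $o(I_4/N\tau^2)$.

It remains to evaluate the one-loop graphs with legs $12,12,34,34$. A tree hanging from the loop would have to carry three of the legs, and vanishes as above. So the legs attach directly to a loop with $j\le4$ vertices, whose value is $I_j$. For $j<4$ we have $|I_1|,I_2\le\mathcal I$ and $|I_3|\le(\mathcal II_4)^{1/2}$, which are all $o(I_4)$.

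For $j=4$ the vertices are cubic, with coefficient 1. The legs have three cyclic orders. A line between a 12-vertex and a 34-vertex carries one replica from each pair. These four choices determine all other lines. The cumulant is therefore

$$\kappa\sim\frac{12I_4}{N\tau^2}.$$

Finally, the moment–cumulant formula gives

$$U_{nn}\sim\binom n2^2\Big(\frac{(n-3)!!}{(n-1)!!}\Big)^2\kappa=\frac{n^2}4\kappa.\qquad∎$$

The same count completes Theorem 1. For $x<0$, Lemma 1 with $\theta=0$ gives $\mathbb E_x|Q|^k\le C_k|x|^{-k/2}$. The limit of (14) is (9) on a single site, with $w=0$, $G=1/|x|$ and cubic vertices only. Each new vertex gains a factor $|x|^{-3/2}$, also in the remainder.

Hence $\mathbb E_xQ^2\sim1/|x|$, and the covariance of $(Q^{12})^2$ and $(Q^{34})^2$ is asymptotic to $12x^{-8}$. So $\mathcal U_2(x)\sim12x^{-6}$.

## IX. Dimensions 1 to 4

We first record estimates for the range-$W$ model in any fixed dimension. With $z=(2W+1)^d-1$ and $p\in[-\pi,\pi]^d$,

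$$\hat S(p)=\frac1z\Big(\prod_{j=1}^d\frac{\sin((W+\frac12)p_j)}{\sin(p_j/2)}-1\Big).$$

For large $W$ this gives $1-|\hat S(p)|\gtrsim\min(1,W^2|p|^2)$. Also $\sum_p\hat S(p)^2=N/z$. Splitting at $|p|=1/W$ bounds the sum in (H) by

$$O\big((L/W)^{\max(d,4)}\log L\big).\tag{18}$$

Under the hypotheses of Theorem 2, $\tau\to0$ and $\tau\gg(W/L)^2\ge N^{-1/3}L^{2\epsilon}$. For $|p|\ll1/W$ we have $1-\hat S(p)\sim W^2|p|^2/6$. The modes with $|p|>1/W$ contribute $O(W^{-d})$ to $I_4$. For $d\le7$, dominated convergence of the Riemann sum therefore gives

$$I_4\sim\frac1{\tau^4\xi^d}\int\frac{d^dk}{(2\pi)^d(1+k^2)^4}=\frac{\Gamma(4-d/2)}{6(4\pi)^{d/2}\tau^4\xi^d}\asymp W^{-d}\tau^{d/2-4}.\tag{19}$$

Now let $d\le4$. By (2), the bound (18) is $O(N^{2/3}L^{-4\epsilon}\log L)$, and $1/z\le N^{-1/3-\epsilon}$. So (H) holds with $\delta=\min(\epsilon/d,1/3)$, and Theorem 1 applies.

The same splitting gives $\mathcal I\lesssim W^{-d}\tau^{d/2-2}\log(1/\tau)$. Hence $\mathcal I/I_4\to0$ and

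$$\frac{\mathcal I^2}{\tau^3I_4}\lesssim\frac{\xi^{6-d}}{W^6}\log^2L\le L^{-6\epsilon}\log^2L\to0.$$

Lemma 5 and (19), with $\tau=W^2/6\xi^2$, give (3).

The exponent $1-d/6$ is the Ginzburg threshold of the cubic theory. It is also the threshold for Airy statistics at the edge of random band matrices [15]. We expect that it cannot be lowered, but have not proved this.

## X. Dimensions 5 and above

Here (2) reads $W\ge L^{1/3+\epsilon}$. The bound (18) is $O(N^{2/3-\epsilon}\log L)$, and $1/z\le N^{-1/3-\epsilon}$. So (H) holds with the same $\delta$, and Theorem 1 applies in every dimension.

For $d=5,6,7$ the splitting gives $\mathcal I\lesssim W^{-d}$. Thus $\mathcal I/I_4\lesssim\tau^{4-d/2}\to0$. Since $\xi\le W^2$,

$$\frac{\mathcal I^2}{\tau^3I_4}\lesssim\frac{\xi^{d-2}}{W^{2d-2}}\le W^{-2}\to0 .$$

Lemma 5 and (19) complete the proof of Theorem 2.

In dimension 7, (3) is proportional to $\xi^5/L^7$, which is not a function of $\xi/L$ alone. This may be why the seven-dimensional data of Ref. [2] showed an effective exponent near 6.

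## XI. Conclusion

For Gaussian Ising spin glasses in the range (2), hyperuniversality is exact. The functions $\mathcal U_n$, their maxima over any fixed window, and the full law of the critical overlap distribution are the same in every dimension.

The paramagnetic amplitude behaves differently. By (3) it depends on $d$ and on $\xi^{6-d}/W^6$. Moreover $U_{44}/U_{22}\to4$, so the constants $K_d$ belonging to $U_{44}$ and $U_{22}$ differ by a factor $4^{1/d}$. They cannot both be independent of dimension in these models.

The proofs do not cover fixed range or bimodal couplings. We have not evaluated $\sup_x\mathcal U_n(x)$, nor proved that it is attained at finite $x$. Theorem 1 reduces both questions, in all dimensions at once, to the SK model.
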